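\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}
\newcommand{\U}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fo}{\mathfrak o}
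\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\sF}{{}^*\!F}
\newcommand{\sR}{{}^*\!R}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ma}{\operatorname{M}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title[Polynomial parametrisation of arithmetic groups]{Polynomial parametrisation of isotropic arithmetic groups and a unit theorem for group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $S$-integral points of every isotropic, simply connected, almost simple group over a number field are the values of a single polynomial matrix. There is no assumption on the rank. This extends the theorems of Vaserstein and Larsen--Nguyen on $\SL_2$, and isotropy is necessary. As applications we parametrise the integral points of all isotropic quadrics, and we determine the finite groups $G$ for which the units of $\Z G$ are given by a closed formula.
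\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group. If $G$ is abelian, then Dirichlet's theorem yields a formula for the units of $\Z G$: each of them is a torsion unit times a monomial $\varepsilon_1^{a_1}\cdots\varepsilon_r^{a_r}$ in fixed units. Kleinert \cite{Kle} asked what should take the place of this unit theorem for non-commutative orders. Writing
\[
\Q G\cong\Ma_{n_1}(D_1)\times\cdots\times\Ma_{n_\ell}(D_\ell),
\]
the group $\U(\Z G)$ is commensurable with the product of its centre and of the groups $\SL_{n_i}(\cO_i)$, for orders $\cO_i$ in the division algebras $D_i$. Two kinds of factors are beyond the reach of the usual constructions of units \cite{JdR}.

\begin{definition}
Let $D$ be a finite-dimensional division algebra over $\Q$.
\begin{enumerate}[(1)]
\item $D$ is an \emph{exceptional division algebra} if it is neither a field nor a totally definite quaternion algebra.
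\item $\Ma_2(D)$ is an \emph{exceptional matrix algebra} if the orders of $D$ have finitely many units.
\end{enumerate}
\end{definition}

The first kind gives cocompact lattices and the second kind gives lattices of rank one. Corveleyn, Janssens and Temmerman \cite{CJT} recently classified the non-nilpotent groups $G$ for which all matrix components of $\Q G$ are exceptional, as a case of Kleinert's virtual structure problem.

Here we return to unit theorems in the original sense, that of a formula with free integer parameters. We show that exceptional matrix components never obstruct such a formula and that exceptional division components always do. This follows from a theorem on arbitrary arithmetic groups, which we present first.

\subsection*{Skolem's problem for arithmetic groups}
Let $F$ be a number field, $S$ a finite set of places containing the archimedean ones, and $R$ the ring of $S$-integers. A \emph{polynomial family} is a set $f(R^n)$, where $f$ is a tuple of polynomials over $F$ in $n$ variables. It is \emph{integral} if $f$ can be taken with coefficients in $R$. Skolem \cite{Sko} raised the following question for $\SL_2(\Z)$.

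\begin{problem*}[Parametrisation problem]
Let $\G\le\SL_N$ be an algebraic group over $F$. Is $\G(R)$ a polynomial family, or at least a finite union of such families?
\end{problem*}

For $\SL_2(\Z)$ the answer is positive by a theorem of Vaserstein \cite{Vas}, and Larsen and Nguyen \cite{LN} extended this to all rings of integers. The other source of examples in the literature is bounded generation by unipotent elements. For bounded generation see \cite{CK,Tav,ER,Mor,MRS}, and \cite{AM} for certain orders in division algebras. That approach cannot work for lattices of rank one, which are not boundedly generated (see the introduction of \cite{CRRZ}). Our first main result solves the problem for all simply connected, almost simple groups.

\begin{maintheorem}\label{thA}
Let $\G\le\SL_N$ be a simply connected, absolutely almost simple group over $F$ such that $\G(R)$ is infinite. Then the following are equivalent:
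\begin{enumerate}[(1)]
\item $\G$ is isotropic over $F$,
\item $\G(R)=f(R^n)$ for some $f\in\G(F[X_1,\dots,X_n])$,
\item $\G(R)$ is a finite union of polynomial families.
\end{enumerate}
In that case, for every integer $m\ge1$ there is an $f\in\G(R[X_1,\dots,X_n])$ with $f\equiv1\bmod m$ such that $f(R^n)$ is a subgroup of finite index in $\G(R)$.
\end{maintheorem}

The main point is that the $S$-rank is allowed to be one. Thus every commensurability class of non-uniform arithmetic lattices in $\operatorname{Spin}(n,1)$, $\SU(n,1)$, $\operatorname{Sp}(n,1)$ or $F_{4(-20)}$ contains a lattice which is a polynomial family. In rank one we know of no earlier case other than the modular group and the Bianchi groups. Theorem~\ref{thA} also has the following elementary consequence.

\begin{maincorollary}\label{corB}
Let $q$ be a non-degenerate quadratic form over $\Z$ in $n\ge3$ variables which is isotropic over $\Q$, and let $a\in\Z$. Then $\{x\in\Z^n\mid q(x)=a\}$ is a finite union of integral polynomial families.
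\end{maincorollary}

This applies to every indefinite form in at least five variables, and to Pythagorean $n$-tuples for every $n\geq 3$. Special cases were obtained in \cite{Vas,FV}. If $q$ is anisotropic, then a look at leading coefficients shows that $q(x)=a$ has only constant polynomial solutions.

\subsection*{A unit theorem}
For orders we obtain the following non-commutative form of Dirichlet's theorem.

\begin{maintheorem}\label{thC}
Let $\cO$ be an order in a finite-dimensional semisimple $\Q$-algebra $B$. Then the following are equivalent:
\begin{enumerate}[(1)]
\item no simple component of $B$ is an exceptional division algebra,
\item there are units $u_1,\dots,u_k$ of $\cO$, central units $\varepsilon_1,\dots,\varepsilon_r$ of $\cO$ and a unit $f$ of $\cO[X_1,\dots,X_n]$ such that
\[
\U(\cO)=\{u_i\,\varepsilon_1^{a_1}\cdots\varepsilon_r^{a_r}f(x)\mid 1\le i\le k,\ a\in\Z^r,\ x\in\Z^n\},
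\]
\item $\U(\cO)$ is a product of finitely many subsets, each of which is a cyclic subgroup or a polynomial family over $\Z$.
\end{enumerate}
\end{maintheorem}

In particular (2) holds for $\Z G$ whenever $G$ is a $p$-group, or has no non-abelian fixed point free quotient. By \cite[Sections 3.3 and 7.1]{CJT}, a non-nilpotent group $G$ of the classification in \emph{loc.\ cit.\ }satisfies (2) exactly when $16\nmid\exp(G)$.

\subsection*{The method and its origins}
We pass to an ultrapower of $F$ and show that the values of polynomial matrices form a subgroup of countable index. This use of compactness is due to Carter, Keller and Paige \cite{Mor}, and we rely on their bound for Mennicke symbols. Completions of ultrapowers of arithmetic groups, and their central extensions, were used for questions of width by Avni and Meiri \cite{AM}.

In Section~\ref{sec:kernel} we replace the arithmetic topology by a topology defined by polynomial matrices. The idea of conjugating polynomial families by non-integral matrices already appears in \cite{Vas}. In contrast with the classical congruence kernel, the resulting kernel is central in every rank. The reason is that conjugation of unipotent elements factors through an affine space (Lemma~\ref{lem:key}). We find local generators of the kernel in Section~\ref{sec:local}, in the spirit of \cite{Ste,Mat,Deo}, and global relations between them in Section~\ref{sec:global}. The proof gives no bound on the degree of $f$ or on the number of variables.

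\medskip
\noindent{\it Conventions and notations.}
\begin{itemize}
\item If $B$ is a subring of an $F$-algebra, $\G(B)$ is the group of points of $\G$ with entries in $B$.
\item ${}^gx=gxg^{-1}$ and $[g,x]=gxg^{-1}x^{-1}$. Affine $k$-space is $\mathbf A^k$.
\item In Sections~\ref{sec:KT}--\ref{sec:global}, $\G$ is simply connected, absolutely almost simple and isotropic over $F$.
\item $P^\pm=MU^\pm$ are opposite minimal parabolic $F$-subgroups. The exponential map identifies $U^\pm$ with the affine space $\fu^\pm$.
\item $\mu_n\colon(U^+\times U^-)^n\to\G$ is the product map. It is dominant for large $n$, so we can fix $n_0$ and an $F$-point $a_0$ at which $\mu_{n_0}$ is smooth.
\item Standard facts on algebraic groups over local and global fields are taken from \cite{BT,PR}.
\end{itemize}

\section{The Kneser--Tits problem over an ultrapower}\label{sec:KT}

\subsection{Recollections on ultrapowers}
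Fix a non-principal ultrafilter on the natural numbers and write ${}^*X$ for the ultrapower of $X$. Elements of $X$ are called \emph{standard}. An ultraproduct of sets is called \emph{internal}, and an ultraproduct of finite sets is called \emph{hyperfinite}. We use \L o\'s's theorem without comment to carry theorems over to internal objects. We also use \emph{saturation}: a countable cover of an internal set by internal sets has a finite subcover. Words always have ordinary finite length, and subgroups are generated in the ordinary sense.

\subsection{Generation by unipotent elements}
For a field $k\supseteq F$, the group $\G(k)^+$ generated by the unipotent elements is already generated by $U^+(k)$ and $U^-(k)$. One has $\G(F)=\G(F)^+$ by \cite[Th\'eor\`eme 8.1]{Gil}. We need the following uniform version, which we assemble from the known methods.

\begin{proposition}\label{prop:KT}
One has $\G(\sF)=\G(\sF)^+$.
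\end{proposition}
\begin{proof}
For a connected group $H$ over $k$, let $\cR H(k)$ be the subgroup of elements which are $R$-equivalent to $1$ in the sense of Manin. By \cite[Th\'eor\`eme 7.2]{Gil}, $\G(k)^+=\cR\G(k)$. Note that every finite extension $k$ of $\sF$ is an ultraproduct of number fields.

\emph{Step 1: $SK_1(D)=1$ for every central simple algebra $D$ over such a field $k$.}
We repeat Wang's argument, by induction on the index. We may assume that $D$ is a division algebra of degree a power of a prime $p$. Let $\Nrd(a)=1$. Extensions of degree prime to $p$ are injective on $SK_1(D)$. After such an extension, $a$ lies in the centraliser $D'$ of a cyclic subfield $E/k$ of degree $p$, with group $\langle\sigma\rangle$. Then $\Nrd_{D'}(a)=\sigma(b)/b$ for some $b\in E^\times$.

If $D'$ ramifies at a real place $w$, then $p=2$, and $b$ has the same sign at $w$ and $\sigma w$. So after multiplying $b$ by an element of $k^\times$, the Hasse--Schilling theorem gives $b=\Nrd_{D'}(y)$. If $g\in D^\times$ induces $\sigma$ on $E$, then $a[g,y]^{-1}\in\SL_1(D')$, and induction applies.

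\emph{Step 2: $H(k)=\cR H(k)$ for simply connected $H$ of type $A$.}
For $H=\SL_1(D)$ the quotient is $SK_1(D)$, by a theorem of Voskresenski\u\i. For $H=\SU(D,\tau)$ it is $\Sigma'/\Sigma$ by \cite{CM}. Here $\Sigma'=\{a\mid\Nrd(a)\in k^\times\}$ and $\Sigma$ is generated by the symmetric units. One has $[D^\times,D^\times]\le\Sigma$ \cite[\S17]{KMRT}. By Step 1 it therefore suffices to show that each $c\in k^\times\cap\Nrd(D^\times)$ is the reduced norm of a symmetric element.

This can be checked over number fields. Let $Z$ be the centre of $D$. The symmetric elements of reduced norm $c$ form a homogeneous space of $\Res_{Z/k}\SL_1(D)$ with geometric stabiliser $\SL_{\deg D}$. By \cite[\S7]{Bor} such a space has a rational point if it has points at all real places. At a real place split in $Z$ it has one because $c$ is a reduced norm. At the other real places it has one because hermitian matrices have arbitrary real determinant.

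\emph{Step 3: reduction to two indices.}
By \cite{PRag} and restriction of scalars we may assume that $\G$ has $F$-rank one. Its index over $\sF$ is the same as over $F$, and we go through the list of \cite{Tit66}. Type $A$ is covered by Step 2. The other classical groups are attached to quadratic forms or to forms over quaternion algebras. For these, and for type $F_4$, the equality $\G(k)=\G(k)^+$ holds over every field of characteristic $0$, see \cite[\S7.2]{PR} and \cite[\S6]{Gil}. The same is true for ${}^2E_{6,1}^{29}$ by \cite{Gar}. There remain ${}^{3,6}D_{4,1}^{9}$ and ${}^2E_{6,1}^{35}$.

\emph{Step 4: the remaining indices.}
In both cases the derived group $M'$ has only factors of type $A$, and it is the kernel of a character $\chi\colon M\to\mathbb G_m$. The norm principle of Gille and Merkurjev \cite{Mer} states that
\[
N_{E/k}\big(\chi(\cR M(E))\big)\subseteq\chi(\cR M(k))
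\]
for finite extensions $E/k$. If $\G$ is quasi-split over $E$, then a coroot is a section of $\chi$, so that $\chi(\cR M(E))=E^\times$.

Let $V$ be a finite set of places of $F$ containing a finite place and all places at which $\G$ is not quasi-split. Choose $n$ and, for $v\in V$, \'etale $F_v$-algebras $E_v$ of degree $n$ over which $\G$ is quasi-split, one of them a field. Let $I\le F^\times$ be the subgroup of finite index formed by the elements which are $n$-th powers at all $v\in V$.

For $c\in I$, each $E_v$ has a generator of norm $c$. Approximate the characteristic polynomials of these generators by a monic polynomial over $F$ with the same constant term. By Krasner's lemma we obtain a field $E$ of degree $n$ over $F$ with $E\otimes F_v\cong E_v$ for $v\in V$, from which $c$ is a norm. The group $\G$ is quasi-split over every completion of $E$, hence over $E$.

It follows that ${}^*I\subseteq\chi(\cR M(\sF))$. Therefore $M(\sF)=M(F)\,\cR M(\sF)\,M'(\sF)$, and all three factors lie in $\G(\sF)^+$. As $\G(\sF)=M(\sF)\G(\sF)^+$, this finishes the proof.
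\end{proof}

\section{The polynomial congruence kernel}\label{sec:kernel}

In this section we construct a central extension of the adelic group. It measures the failure of the integral points to be values of polynomial matrices.

\subsection{The polynomial topology}
A \emph{level} is a positive element $m$ of ${}^*\Z$. The sets $m\,\sR$ are a basis of neighbourhoods of $0$ for a ring topology on $\sF$. This induces the \emph{congruence topology} on $\G(\sF)$, in which the principal congruence subgroups $\Gamma(m)\le\G(\sR)$ are a basis at $1$.

Let $\mathcal P$ be the countable set of all $f\in\G(R[X_1,\dots,X_n,T])$ with $f(X,0)=1$, where $n$ varies. We stress that these matrices are standard. Put
\[
\Delta(m):=\{f(x,m)\mid f\in\mathcal P,\ x\in\sR^{\,n}\}.
\]
Multiplying matrices in disjoint sets of variables $X_i$ shows that $\Delta(m)$ is a subgroup of $\Gamma(m)$. Replacing $f$ by $f(X,X_0T)$ shows that $\Delta(mm')\le\Delta(m)$.

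\begin{lemma}\label{lem:denom}
Let $\phi\colon\mathbf A^k\to\G$ be a morphism over $F$. There are standard integers $c,l\ge1$ such that for all levels $d,m$ and all $a\in d^{-1}\,\sR^{\,k}$ one has
\[
\phi(a+cd^lm\,\sR^{\,k})\subseteq\phi(a)\Delta(m)\qquad\text{and}\qquad{}^{\phi(a)}\Delta(cd^lm)\le\Delta(m).
\]
\end{lemma}
\begin{proof}
Choose $c_0$ and $l_0$ such that the matrices $c_0\phi^{\pm1}$ have coefficients in $R$ and degree at most $l_0$. Put $c=c_0^2$ and $l=2l_0$. For $f\in\mathcal P$ and new variables $Y=(Y_1,\dots,Y_k)$ and $D$, consider
\[
\phi(Y/D)^{-1}\phi(Y/D+cD^lTX)\qquad\text{and}\qquad\phi(Y/D)\,f(X,cD^lT)\,\phi(Y/D)^{-1}.
\]
Each matrix has the form $1+cD^lTg$, where $cD^lg$ is polynomial with coefficients in $R$. So both lie in $\mathcal P$. Now substitute $Y=da$, $D=d$ and $T=m$.
\end{proof}

By Proposition~\ref{prop:KT}, every element of $\G(\sF)$ is a value of some $\mu_n$. By the lemma, the groups $\Delta(m)$ are therefore a basis at $1$ for a Hausdorff group topology on $\G(\sF)$. We call it the \emph{polynomial topology}. It is finer than the congruence topology, and every $F$-morphism from an affine space to $\G$ is continuous for it.

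\subsection{Centrality}
The next lemma replaces the assumption of higher rank. Its proof uses a partition of unity, as in Suslin's proof of the normality of elementary subgroups.

\begin{lemma}\label{lem:key}
The morphism $\G\times U^\pm\to\G$, $(g,u)\mapsto gug^{-1}$, factors over $F$ through an affine space.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat $U^+$. Choose $r$ with $(\ad W)^{r+1}=0$ for all $W\in\fu^-$, and define
\[
\psi\colon\fu^-\times\mathbf A^1\times\fu^+\to\G,\qquad\psi(W,D,Y)=\exp\big(D^r\Ad(\exp(W/D))Y\big).
\]
The argument of the outer exponential is polynomial in $(W,D,Y)$. It is nilpotent for $D\neq0$, hence always. Thus $\psi$ is a morphism.

The big cell $U^-P^+$ is the set where some $\delta\in F[\G]$ does not vanish. On it, write $g=\exp(W(g))\,p(g)$ with $p(g)\in P^+$. Choose $j\ge1$ such that $\delta^jW$ and $\delta^j\Ad(p)$ are regular on $\G$, and put $l=j(r+1)$. Then
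\[
\exp\big(\delta(g)^l\Ad(g)Y\big)=\psi(\alpha(g,Y)),\qquad\alpha:=\big(\delta^jW,\ \delta^j,\ \delta^j\Ad(p)Y\big).
\]
This holds on the big cell, hence on all of $\G\times\fu^+$.

As $\G(F)$ is Zariski dense, finitely many translates $g_iU^-P^+$ with $g_i\in\G(F)$ cover $\G$. So there are $\rho_i\in F[\G]$ with $\sum_i\rho_i(g)\delta(g_i^{-1}g)^l=1$. Since scalar multiples of $\Ad(g)Y$ commute, we obtain the factorisation
\[
g\exp(Y)g^{-1}=\prod_i g_i\,\psi\big(\alpha(g_i^{-1}g,\rho_i(g)Y)\big)\,g_i^{-1}.\qedhere
\]
\end{proof}

From now on a \emph{place} is a place outside $S$. Let $\A$ be the ultrapower of the restricted product of the fields $F_v$, and let $\widehat R\subset\A$ be the ultrapower of $\prod_vR_v$. We give $\A$ the ring topology with basis $m\widehat R$ at $0$. Then $\sF$ is dense in $\A$, and $\G(\sF)$ is dense in $\G(\A)$ by strong approximation.

Complete $\G(\sF)$ for the two-sided uniformity of the polynomial topology. The inclusions of $U^\pm(\sF)$ extend to continuous homomorphisms from $U^\pm(\A)$ to the completion, which we write as $u\mapsto\tilde u$. Let $\cG$ be the subgroup generated by their images. It contains $\G(\sF)$ as a dense subgroup. The identity of $\G(\sF)$ extends to a continuous homomorphism
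\[
\pi\colon\cG\to\G(\A),\qquad\pi(\tilde u)=u.
\]
We call $C:=\ker\pi$ the \emph{polynomial congruence kernel}.

\begin{proposition}\label{prop:central}
The group $C$ is central in $\cG$.
\end{proposition}
\begin{proof}
Let $u\in U^\pm(\sF)$. By Lemmas~\ref{lem:denom} and~\ref{lem:key}, the map $g\mapsto gug^{-1}$ is continuous from the congruence topology to the polynomial topology. If a net $(g_i)$ in $\G(\sF)$ tends to $c\in C$, then it tends to $1$ in the congruence topology. Hence $cuc^{-1}=\lim g_iug_i^{-1}=u$. The elements $u$ generate a dense subgroup of $\cG$.
\end{proof}

For an internal set $V$ of places, let $\A_V$ be the corresponding direct factor of $\A$. Let $\cG_V$ be generated by the $\tilde u$ with $u\in U^\pm(\A_V)$. In a central extension, commutators of lifts of commuting elements are bimultiplicative. The group $\pi(\cG_V)$ is perfect, since each $u\in U^\pm(\A_V)$ is a commutator with the $V$-component of a suitable element of $M(F)$. Therefore
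\begin{equation}\label{eq:commute}
[\cG_V,\cG_{V'}]=1\quad\text{and}\quad\cG_{V\cup V'}=\cG_V\cG_{V'}\qquad\text{if }V\cap V'=\emptyset.
\end{equation}

\subsection{The obstruction group}
Fix a standard level $m_0$, and let $\Omega$ be the closure of $\Delta(m_0)$ in $\cG$. This is an open subgroup and $\Omega\cap\G(\sF)=\Delta(m_0)$. We put
\[
\overline C:=C/(C\cap\Omega),
\]
and denote by $\kappa\colon C\Omega\to\overline C$ the natural homomorphism, whose kernel is $\Omega$.

\begin{lemma}\label{lem:places}
There is a finite set $V_0$ of places of $F$ such that the following hold.
\begin{enumerate}[(1)]
\item For $v\notin V_0$, the groups $\G$ and $P^\pm$ have good reduction at $v$. In particular $\G$ is quasi-split over $R_v$ and splits over an unramified extension.
\item There is an $n$ such that $\G(R_v)=(U^+(R_v)U^-(R_v))^n$ for all $v\notin V_0$.
\item If $u\in U^\pm(\widehat R)$ is trivial at $V_0$, then $\tilde u\in\Omega$.
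\item For $v\in V_0$, the map $\pi\colon\cG_{\{v\}}\to\G(\sF_v)$ is open.
\item $\pi(\Omega)$ contains the closure of $\Gamma(m_1)$ for a standard $m_1$. Moreover $\pi(\cG_V)=\G(\A_V)$ for all $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is standard, and (3) is Lemma~\ref{lem:denom} for $\phi=\exp$ and $a=0$.

For (2), let $v$ have large residue field. By Hensel's lemma at $a_0$, the image of the $R_v$-points under $\mu_{n_0}$ contains a coset of the first congruence subgroup. By the Lang--Weil estimates, its reduction has density at least some fixed $\epsilon>0$ in the finite group of points of $\G$. It also generates that group, as $\G$ is simply connected. A generating set of density $\epsilon$ gives diameter at most $3/\epsilon$, and (2) follows.

For $v\in V_0$ and $a$ a point over $\sF_v$, evaluate the word $\mu_{n_0}(a_0)^{-1}\mu_{n_0}(a)$ in $\cG_{\{v\}}$. It tends to $1$ as $a$ tends to $a_0$. By Lemma~\ref{lem:denom} and continuity, it lies in $\Omega$ for all $a$ in a ball of standard radius around $a_0$. The implicit function theorem now gives (4). Together with (2) and (3) it gives the first part of (5). Finally $\pi(\cG)$ is open and dense, so $\pi$ is surjective, and we project to $V$.
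\end{proof}

The places in $V_0$ are called \emph{bad} and all other places, standard or not, are called \emph{good}. We may enlarge $V_0$, so that the residue characteristics of the good places exceed any given constant. The next two sections prove the following.

\begin{theorem}\label{thm:countable}
The group $\overline C$ is countable.
\end{theorem}

\section{Local generators}\label{sec:local}

\subsection{Canonical lifts and symbols}
We first record two classical tools in the form in which we use them.

\begin{lemma}\label{lem:lift}
Let $N\le\G(\A)$ be a uniquely divisible nilpotent group normalised by $g\in\G(\A)$. Suppose that $g$ acts diagonalisably on the rational Lie algebra $\mathfrak n$ of $N$, with finitely many eigenvalues, all among $2,4,8,\dots$ Then $\pi$ has a unique splitting $n\mapsto\tilde n$ over $N$ which commutes with conjugation by $g$.
\end{lemma}
\begin{proof}
The groups $H_1(N,\Z)$ and $H_2(N,\Z)$ are subquotients of $\mathfrak n$ and $\bigwedge^2_\Q\mathfrak n$. So $g-1$ is invertible on them, and hence on $H^1(N,C)$ and $H^2(N,C)$. The class of the extension is fixed by $g$, so it vanishes. The splittings form a torsor under $H^1(N,C)$, on which $g$ has exactly one fixed point.
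\end{proof}

By uniqueness, these \emph{canonical lifts} are compatible with conjugation and with passage to subgroups, and two commuting choices of $g$ give the same lift. On $U^\pm(\A_V)$ they are the lifts defined before. If $n=[g,n']$, then
\begin{equation}\label{eq:liftcomm}
\tilde n=[\tilde g,\tilde n']\qquad\text{for arbitrary lifts $\tilde g$ of $g$ and $\tilde n'$ of $n'$}.
\end{equation}

Let $k$ be a commutative $\Q$-algebra and let a homomorphism $\SL_2(k)\to\G(\A)$ be given. Write $x^\pm(u)$ for the canonical lifts of the images of the upper and lower elementary matrices. For $s,t\in k^\times$ put
\[
w(t)=x^+(t)x^-(-t^{-1})x^+(t),\qquad h(t)=w(t)w(1)^{-1},\qquad c(s,t)=h(s)h(t)h(st)^{-1}\in C.
\]
One has ${}^{w(t)}x^\pm(u)=x^\mp(-t^{\mp2}u)$. As in \cite[\S\S6--7]{Ste} and \cite[\S5]{Mat}, this formally implies $c(s,1)=1$ and
\begin{equation}\label{eq:symbols}
\begin{gathered}
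c(s,t)c(st,r)=c(s,tr)c(t,r),\qquad c(s,t)=c(t^{-1},s)=c(s,-st),\\
c(s,rt^2)=c(s,r)c(s,t^2),\qquad c(s,t)=c(s,(1-s)t)=c((1-t)s,t),
\end{gathered}
\end{equation}
whenever the arguments are units. If $g\in\cG$ satisfies ${}^gx^\pm(u)=x^\pm(r^{\pm1}u)$, then ${}^gw(t)=w(rt)$ and so
\begin{equation}\label{eq:torus}
[g,h(t)]=c(t,r)^{-1}.
\end{equation}

\subsection{An Iwasawa decomposition}
We consider two situations at once.
\begin{enumerate}
\item[(G)] $V$ is a hyperfinite set of good places, $k=\A_V$ and $\fo=k\cap\widehat R$.
\item[(B)] $V=\{v\}$ is a bad place, $k=\sF_v$, and $\fo$ is the valuation ring of the elements whose absolute value is bounded by a standard number.
\end{enumerate}
Let $\cK_V$ be generated by the $\tilde u$ with $u\in U^\pm(\fo)$. Then $\pi(\cK_V)=\G(\fo)$. In case (G) this is Lemma~\ref{lem:places}(2). In case (B), an element of $\G(\fo)$ is an element of $\G(F_v)=\G(F_v)^+$ times an element infinitely close to $1$, and the latter is of the form $\mu_{n_0}(a_0)^{-1}\mu_{n_0}(a)$ with $a$ infinitely close to $a_0$.

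At each place of $V$ choose a maximal split torus $T\le M$, and unipotent radicals $N^\pm\supseteq U^\pm$ of opposite minimal parabolic subgroups containing $T$. We take them over $R_v$ in case (G) and over $F_v$ in case (B). A \emph{root} is a non-multipliable root of $T$. For a root $b$, let $U_b$ be the root group, which includes the contribution of $b/2$.

Each root $b$ comes with a homomorphism $\SL_2\to\G$ over $\fo$ which restricts to the coroot $b^\vee$. We write $x_b^\pm,w_b,h_b,c_b$ for the associated elements. In case (G) this homomorphism extends to $\SL_2(k_b)$, where $k_b$ is the unramified extension of $k$ which parametrises the root space of $b$. If $b$ is long, then $k_b=k$.

Let $e$ be the order of the automorphism group of the absolute root system. We define $\Sigma_V\le C$ as follows. In case (G) it is generated by the symbols $c_b(s,t)$ with $b$ long. In case (B) it is generated by the elements $[\tilde s,\tilde t]^{e^2}$, where $\tilde s,\tilde t$ lift two points of a common maximal $k$-torus.

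\begin{proposition}\label{prop:local}
In both cases $C\cap\cG_V\le(C\cap\cK_V)\,\Sigma_V$.
\end{proposition}
\begin{proof}
Write $\cK=\cK_V$ and $C_0=(C\cap\cK)\Sigma_V$. In case (G), by \eqref{eq:commute}, we may cut $V$ into finitely many internal pieces and treat them separately. So we assume that the type of $\G$ is constant on $V$.

Apply \eqref{eq:liftcomm} with $g=\nu(2)^{\pm1}$, where $\nu$ is the sum of the positive coroots. The numbers $2$ and $2^j-1$, for the positive weights $j$ of $\nu$, are units of $\fo$. So $n'\mapsto[g,n']$ is a bijection of $N^\pm(\fo)$, and the canonical lifts of $N^\pm(\fo)$ lie in $\cK$. Let $Z$ be the centraliser of $T$.

\emph{Step 1: $C_0$ contains $c_b(t,r)$ and $[\tilde z,h_b(t)]$ for all $t,r\in k^\times$ and $z\in Z(\fo)$. In case (G) one may take $r\in k_b^\times$.}
In case (G) let $b$ be short. There is a long root $a$ with $\langle b,a^\vee\rangle=1$. By \eqref{eq:torus} for $b$, we have $[h_a(t),h_b(r)]=c_b(r,t)^{-1}$. By \eqref{eq:torus} for $a$, the same commutator lies in $\Sigma_V$. As $c_b(t,r)=c_b(r^{-1},t)$, this settles the symbols. The commutators are then covered by \eqref{eq:torus}.

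In case (B) every element of $k^\times$ has the form $s^{2e^2}\epsilon$ with $\epsilon\in\fo^\times$. By \eqref{eq:symbols}, \eqref{eq:torus} and bimultiplicativity of commutators, we may assume modulo $\Sigma_V$ that $t,r\in\fo^\times$. Then the elements lie in $C\cap\cK$.

Now let $D$ be generated by $C_0$ and the $h_b(t)$, for $b$ simple and $t\in k^\times$. Let $\cW\le\cK$ be generated by the $w_b(1)$, for $b$ simple, and by $\cK\cap\pi^{-1}Z(\fo)$. By Step 1, each element of $D$ has the form $c\prod_bh_b(t_b)$ with $c\in C_0$. Step 1 and the formula ${}^dw_b(1)=h_b(b(\pi d))w_b(1)$, for $d\in D$, show that $\cW$ normalises $D$.

\emph{Step 2: $\widetilde{U}_{-b}(k)\subseteq\cK D\,\widetilde U_b(k)$ for $b$ simple.}
Let $u\in U_{-b}(k)$. Where $u$ is integral, its lift lies in $\cK$. After cutting $V$ we may thus assume that $u$ is nowhere integral. The Bruhat decomposition gives
\[
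\tilde u=\tilde u'\,n(u)\,\tilde u''\qquad\text{with } u',u''\in U_b(k)\text{ and }\pi(n(u))\in\pi(w_b(1))Z(k).
\]
It suffices to show that $u'$ is integral and that $n(u)\in\cW D$. The latter property is invariant under conjugation of $u$ by $b^\vee(k^\times)$. It holds whenever $u,u',u''$ are all integral.

In case (B), some conjugate $u_0$ of $u$ under $b^\vee(k^\times)$ is integral and not infinitely close to $1$. The maps $u\mapsto u',u''$ are continuous on $U_{-b}(F_v)\setminus\{1\}$, so $u_0'$ and $u_0''$ are integral. Passing from $u_0$ to $u$ expands $U_{-b}$ and contracts $U_b$. Hence $u'$ is integral too.

In case (G), suppose first that $b/2$ does not occur. Then $\tilde u=x_b^-(y)$, $\tilde u'=x_b^+(y^{-1})$ and $n(u)=w_b(-y^{-1})$. Write $-y^{-1}=t\epsilon$ with $t\in k^\times$ and $\epsilon$ an integral unit of $k_b$. Then $n(u)=c_b(t,\epsilon)^{-1}h_b(t)w_b(\epsilon)\in\cW D$.

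Otherwise we are in an unramified $\SU_3$, and $u$ has coordinates $(\alpha,\beta)$ with $\alpha\bar\alpha=\beta+\bar\beta$. The coordinates of $u'$ and $u''$ have valuations $v(\alpha)-v(\beta)$ and $-v(\beta)$. As $2v(\alpha)\ge v(\beta)$, they are integral whenever $v(\beta)\le0$, and in particular for our $u$. Conjugating and cutting $V$, we are left with the cases $v(\beta)=0$ and $v(\beta)=-1$. In the first, $u,u',u''$ are integral.

In the second, $\alpha$ is integral. So $u=zy$ with $z=(0,(\beta-\bar\beta)/2)$ and $y$ integral. We have $n(z)\in\cW D$ by the previous case, and
\[
n(z)^{-1}n(u)={}^{n(z)^{-1}}(\tilde u'^{-1}\tilde z')\cdot\tilde z''\tilde y\,\tilde u''^{-1}.
\]
The images of $n(z)$ and $n(u)$ are antidiagonal matrices whose entries have the same valuations. So the left side lies over $Z(\fo)$. The last three factors on the right lie in $\cK$. Hence the first factor is the canonical lift of an integral element of $U_{-b}$, and it lies in $\cK$ as well. Thus $n(z)^{-1}n(u)\in\cW$.

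\emph{Step 3: conclusion.}
Put $X=\cK D\widetilde N^+(k)$. Write $N^+=U_bN_b$, where $N_b$ is the unipotent radical of the standard parabolic subgroup attached to the simple root $b$. Then
\[
Xw_b(1)^{\pm1}=\cK\,\widetilde U_{-b}(k)\,D\,\widetilde N_b(k)\subseteq X
\]
by Step 2. So $X$ is stable under right multiplication by $\widetilde N^+(k)$ and the $w_b(1)^{\pm1}$, hence by $\widetilde N^-(k)$. Therefore $\cG_V\subseteq X$.

Let $c\in C\cap\cG_V$ and write $c=gc_0\prod_bh_b(t_b)\,\tilde n$ with $g\in\cK$ and $c_0\in C_0$. Then $\prod_bb^\vee(t_b)\,n\in\G(\fo)$. This forces $n\in N^+(\fo)$ and $t_b\in\fo^\times$ for all $b$. Hence $cc_0^{-1}\in C\cap\cK$.
\end{proof}

\section{Global relations}\label{sec:global}

In this section we prove Theorem~\ref{thm:countable}. At the good places we gather all long root symbols in one global $\SL_2$. The bad places are then compared with the good ones by means of global tori.

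\subsection{A global $\SL_2$ with prescribed local factors}

\begin{lemma}\label{lem:jordan}
Let $V$ be a finite set of good places of $F$. There are a field extension $L/F$ of degree at most $\dim\G$ and an $F$-homomorphism $\phi\colon\Res_{L/F}\SL_2\to\G$ such that:
\begin{enumerate}[(1)]
\item $\phi$ maps the upper and lower unipotent subgroups into $U^+$ and $U^-$,
\item every $v\in V$ lies below a place $w$ of $L$ such that $\phi$ maps $\SL_2(L_w)$ isomorphically onto a $\G(F_v)$-conjugate of a long root subgroup $\SL_2(F_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta$ be the highest relative root over $F$. Its coroot defines a grading $\fg=\bigoplus_{|i|\le2}\fg_i$ in which $\fg_{\pm2}$ are the root spaces of $\pm\theta$. Every non-zero element of $\fg_2$ belongs to an $\fsl_2$-triple with middle term $d\theta^\vee(1)$. Fix one such triple, with nilpotent terms $e_\pm$, and let $H$ be its centraliser in $\G$.

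By \cite{Tit62}, $J=\fg_2$ is a Jordan algebra with product $xy=\frac12[[x,e_-],y]$ and unit $e_+$. Moreover $\fg_{-2}\oplus\fg_0\oplus\fg_2=(\fsl_2\otimes J)\oplus\operatorname{Lie}H$, with
\[
[a\otimes x,b\otimes y]=[a,b]\otimes xy+\operatorname{tr}(ab)\langle x,y\rangle .
\]
The pairing $\langle\,,\rangle$ is alternating and satisfies $\langle xy,z\rangle+\langle yz,x\rangle+\langle zx,y\rangle=0$. The element $\langle x,y\rangle$ acts on $J$ as a fixed non-zero multiple of $[L_x,L_y]$, where $L_x$ is multiplication by $x$.

Let $x\in J$ and $L=F[x]$. The identities give $\langle x^i,x^j\rangle=j\langle x^{i+j-1},x\rangle$ and $\langle1,\cdot\rangle=0$, so the pairing vanishes on $L$. Hence $\fsl_2\otimes L$ is a subalgebra of $\fg$. For $0\neq y\in L$, the map $(\ad y)^2$ is injective on $\fg_{-2}$, so $y^2$ is not a zero divisor of $L$. Thus $L$ is a field, and the subalgebra integrates to a homomorphism $\phi$ satisfying (1).

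It remains to choose $x$. For $v\in V$, the space $J_v=J\otimes F_v$ contains a highest root vector. Its conjugates $c$ under the centraliser of $\theta^\vee$ span $J_v$, because $\fg_2$ is an irreducible $\fg_0$-module. They satisfy $[c,[c,\fg]]=F_vc$, and $c^2=\lambda c$, where $\lambda$ is a non-zero constant times the Killing form of $c$ and $e_-$. So after scaling, one of them is an idempotent $c_v$.

The tangent space at $c_v$ to the scheme of idempotents is $\{y\mid c_vy=y/2\}$. For such $y$ one has $[L_{c_v},L_y]c_v=-y/4$. Hence all idempotents near $c_v$ are $H(F_v)$-conjugate to $c_v$.

Take $x\in J$ close to $c_v$ for all $v\in V$. The eigenvalues of $L_x$ are close to $0$, $\frac12$ or $1$. The spectral projection for those close to $1$ is $p(L_x)$ for a polynomial $p$ over $F_v$. Then $c=p(x)\in L\otimes F_v$ is an idempotent close to $c_v$, so it is conjugate to a long root vector. From $[c,[c,\fg]]=F_vc$ we see that $F_vc$ is a factor $L_w$ of $L\otimes F_v$. Two $\fsl_2$-triples with the same nilpositive term are conjugate, and root subgroups $\SL_2$ embed in the simply connected group $\G$. This gives (2).
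\end{proof}

\subsection{The good places}
Let $B$ be a commutative ring and $q\in B$. Let $W(q)$ be the set of unimodular pairs $(a,b)\equiv(1,0)\bmod q$. A \emph{Mennicke symbol} \cite{BMS} is a map $\sigma$ from $W(q)$ to a group such that
\[
\sigma(a,b+tqa)=\sigma(a,b)=\sigma(a+tb,b)\quad(t\in B),\qquad\sigma(a,b_1b_2)=\sigma(a,b_1)\sigma(a,b_2).
\]

\begin{theorem}[Carter--Keller--Paige]\label{thm:CKP}
Let $B$ be an ultraproduct of rings of $S$-integers of number fields of degree at most $d$, and let $q\in B$. The values of a Mennicke symbol on $W(q)$ generate a finite group whose order is bounded in terms of $d$.
\end{theorem}

Indeed, \cite[Theorem 3.11]{Mor} bounds the universal Mennicke group of every domain satisfying certain first-order axioms. By \cite[\S\S2--3]{Mor}, rings of $S$-integers satisfy these axioms with parameters depending only on the degree.

\begin{proposition}\label{prop:good}
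The groups $\kappa(C\cap\cG_V)$, for $V$ a hyperfinite set of good places, generate a finite subgroup $\overline C_{\rm good}$ of $\overline C$.
\end{proposition}
\begin{proof}
These groups form a directed family, so it suffices to bound their order independently of $V$. As $\cK_V\le\Omega$, Proposition~\ref{prop:local} shows that it is enough to bound $\kappa(\Sigma_V)$.

Apply Lemma~\ref{lem:jordan} internally to $V$. We obtain a finite extension $L$ of $\sF$, with internal ring of $S$-integers $B$, and a homomorphism $\phi$. Put $\A_L=\A\otimes L$, and let $\widehat B$ be the closure of $B$ in it. The lifts $x^\pm\colon\A_L\to\cG$ are continuous. After conjugating $\phi$ by a diagonal matrix, we may assume that $x^-(\widehat B)\le\Omega$. For an internal set $Y$ of places of $L$, a subscript $Y$ denotes a word evaluated on the $Y$-components of its letters. As in \eqref{eq:commute}, words supported on disjoint sets commute.

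Choose an even level $q$ which is not a unit of $B$ and satisfies $x^+(q\widehat B)\le\Omega$. Let $Y_0$ be the set of places of $L$ dividing $q$. Replacing $q$ by an internal power, we may assume by continuity that $h(a)_{Y_0}\in\Omega$ for all $a\equiv1\bmod q$.

\emph{Step 1: a formula of Kubota type.}
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(B)$ be congruent to $1$ modulo $q$, and let $Y$ be the set of places dividing $a$. In $\cG$ we have
\[
\phi(\gamma)=x^-(c/a)\,h(a)\,x^+(b/a).
\]
The components of this word on $Y_0$ and outside $Y_0\cup Y$ lie in $\Omega$. On $Y$ the element $b$ is a unit. Using $x^+(t)=x^-(t^{-1})w(t)x^-(t^{-1})$, the component on $Y$ becomes
\[
\big(c(a,b/a)\,x^-(d/b)\,w(b)\,x^-(a/b)\big)_Y .
\]
The last three factors lie in $\Omega$, and $c(a,b/a)=c(a,-b)$. Hence $\phi(\gamma)\in C\Omega$ and
\[
\sigma(a,b):=\kappa(\phi(\gamma))=\kappa\big(c(a,-b)_Y\big).
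\]

\emph{Step 2: $\sigma$ is a Mennicke symbol.}
The first two relations follow by multiplying $\gamma$ on the right by $x^+(tq)$ and by conjugating it by $x^-(t)$. Both elements lie in $\Omega$.

For the third we work on $Y$. If $u$ and $1-u$ are invertible, then \eqref{eq:symbols} gives $c(u,1-u)=1$ and $c(au,1-u)=c(a,1-u)$. The cocycle relation then yields
\[
c(a,u(1-u))=c(a,u)\,c(a,1-u).
\]
Let $b_1,b_2$ be integral units on $Y$. No place of $Y$ is dyadic, so there are invertible $s_1,s_2$ with $b_1s_1^2+b_2s_2^2=1$. Take $u=b_1s_1^2$ and cancel the squares by \eqref{eq:symbols}. We get $c(a,b_1b_2)=c(a,b_1)c(a,b_2)$. Finally
\[
\kappa(c(a,-1)_Y)=\kappa(c(a,a-1)_Y)=\sigma(a,1-a)=\sigma(1,1-a)=1.
\]
So $\sigma$ is multiplicative in $b$.

\emph{Step 3: every element of $\kappa(\Sigma_V)$ is a value of $\sigma$.}
All long root subgroups are conjugate, and symbols are central. By Lemma~\ref{lem:jordan}(2), each $z\in\Sigma_V$ is therefore the value of a word in $x^\pm(\A_L)$ whose value in $\SL_2(\A_L)$ is trivial. Approximate its letters by elements of $L$. We obtain $\gamma\in\SL_2(B)$, congruent to $1$ modulo $q$, with $\phi(\gamma)\in z\Omega$. Thus $\kappa(z)$ is a value of $\sigma$.

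The degree of $L$ is bounded independently of $V$, so Theorem~\ref{thm:CKP} completes the proof.
\end{proof}

\subsection{The bad places}

\begin{proposition}\label{prop:bad}
Let $v\in V_0$ and $V=\{v\}$. Then $\kappa(C\cap\cK_V)$ is countable and $\kappa(\Sigma_V)\le\overline C_{\rm good}$.
\end{proposition}
\begin{proof}
An element of $\cK_V$ is the value in $\cG$ of a word $\mu_n(a)$, where $a$ has coordinates in $d^{-1}\widehat R$ for a standard $d$. For $c,l$ as in Lemma~\ref{lem:denom}, the group $d^{-1}\widehat R/cd^lm_0\widehat R$ is finite and is represented by elements of $F$. That lemma and continuity give $\cK_V\subseteq\G(F)\Omega$. As $\G(F)$ is countable, the first assertion follows.

Let $s,t$ lie in a maximal torus over $\sF_v$. Every maximal $F_v$-torus is $\G(F_v)$-conjugate to one defined over $F$, and $[\tilde s,\tilde t]$ is central. So we may assume that $s,t\in H(\sF_v)$ for a maximal torus $H$ over $\sF$.

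The splitting field $E$ of $H$ has degree dividing $e$. Weak approximation for $H$ over $E$, followed by the norm map, shows that the closure of $H(\sF)$ in $H(\A_{V_0})$ contains all $e$-th powers. Choose $x,y\in H(\sF)$ close to $s^e,t^e$ at $v$, and close to $1$ at the other bad places.

Write $x$ and $y$ as words in $U^\pm(\sF)$. Let $V'$ be the hyperfinite set of good places at which some letter is not integral. By \eqref{eq:commute} and Lemma~\ref{lem:places}(3),
\[
1=[x,y]\in[x_{V'},y_{V'}]\prod_{w\in V_0}[x_w,y_w]\cdot\Omega .
\]
All these commutators lie in $C$. By Lemma~\ref{lem:places}(4), $[x_w,y_w]$ depends continuously on the images of $x$ and $y$ in $\G(\sF_w)$. For a close enough approximation, its class in $\overline C$ is thus trivial for $w\neq v$, and equal to the class of $[\tilde s,\tilde t]^{e^2}$ for $w=v$. So the latter is the inverse of $\kappa([x_{V'},y_{V'}])\in\overline C_{\rm good}$.
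\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
Write $c\in C$ as a word in $U^\pm(\A)$, and let $V$ be the hyperfinite set of good places at which some letter is not integral. By \eqref{eq:commute}, $c$ is a product of elements of $C\cap\cG_{\{v\}}$ for $v\in V_0$, an element of $C\cap\cG_V$, and an element of $C\cap\Omega$. By Propositions~\ref{prop:local}, \ref{prop:good} and~\ref{prop:bad}, $\overline C$ is generated by finitely many countable subgroups.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thA}]
Suppose that $\G$ is isotropic. We start with the last assertion, for $m=m_0$. Let $\Lambda$ be the union of the standard families $f(R^n,m_0)$ with $f\in\mathcal P$. The product of two of these families is again one. Replacing $f$ by $f(X,X_0T)$ adds the value $1$, so any two of them are contained in a third. In particular $\Lambda$ is a subgroup of $\G(R)$.

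By Lemma~\ref{lem:places}(5), $\kappa$ is defined on $\Gamma(m_1)$, which has finite index in $\G(\sR)$. Its kernel there lies in $\Delta(m_0)$. By Theorem~\ref{thm:countable}, $\Delta(m_0)$ has countable index in $\G(\sR)$. Hence $\G(\sR)$ is a countable union of translates of the internal sets $f(\sR^{\,n},m_0)$. By saturation finitely many suffice. By \L o\'s's theorem there are $f\in\mathcal P$ and $\gamma_1,\dots,\gamma_k\in\G(R)$ with
\begin{equation}\label{eq:cover}
\G(R)=\bigcup_{i=1}^k\gamma_i\,f(R^n,m_0).
\end{equation}
So $\Lambda$ has finite index, and it is the union of the translates with $\gamma_i\in\Lambda$. These finitely many $\gamma_i$ lie in a single family. Thus $\Lambda$ is itself one of our families, as required.

Next we deduce (2). Write $\gamma_i=\prod_j\exp(Y_j)$ with $Y_j\in\fu^\pm(F)$, and put $g(T)=\prod_j\exp(TY_j)$. The coefficients of $g$ are integral outside a finite set $V$ of places. For $v\in V$ we have $g(t)\in\G(R_v)$ whenever $t$ is $v$-adically close to $0$ or to $1$. For a suitable $l$, every $l$-th power in $R_v$ is that close to $0$ or to $1$, for all $v\in V$. So $p_i(T):=g(T^l)$ satisfies
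\[
p_i(R)\subseteq\G(R),\qquad p_i(0)=1,\qquad p_i(1)=\gamma_i .
\]
By \eqref{eq:cover}, the set of values of $p_1(T_1)\cdots p_k(T_k)f(X,m_0)$ is exactly $\G(R)$.

Clearly (2) implies (3). Assume (3). As $\G(R)$ is infinite, there is a non-constant $f\in\G(F[T])$. Let $YT^j$, with $0\neq Y\in\fg(F)$, be the leading term of $f'f^{-1}$. By induction, $f^{(r)}f^{-1}$ equals $Y^rT^{jr}$ plus terms of lower degree. Since $f^{(r)}=0$ for large $r$, the element $Y$ is nilpotent. Hence $\G$ is isotropic.
\end{proof}

\begin{remark}\label{rem:semisimple}
Let $\G$ be a simply connected semisimple $\Q$-group whose $\Q$-simple factors are isotropic. It is a product of restrictions of scalars of groups as in Theorem~\ref{thA}. Expanding each variable in an integral basis, we see that the last assertion of that theorem holds for $\G(\Z)$. Moreover, given a $\Q$-representation $\rho$, the matrices $\rho(f)^{\pm1}$ have integer coefficients once $m$ is divisible enough.
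\end{remark}

\begin{proof}[Proof of Corollary~\ref{corB}]
All $\Q$-simple factors of $\G=\operatorname{Spin}(q)$ are isotropic. For $n=4$ this holds because $\G=\Res_{E/\Q}\SL_2$ for a quadratic \'etale algebra $E$. By Remark~\ref{rem:semisimple}, some subgroup $\Lambda$ of finite index in $\G(\Z)$ acts on $\Z^n$, and each of its orbits is an integral polynomial family.

If $a\neq0$, the quadric $q=a$ is a closed orbit of $\G$, so its integral points form finitely many $\Lambda$-orbits \cite[Theorem 6.9]{BHC}. If $a=0$, the primitive solutions form finitely many orbits by the finiteness of the number of cusps. One more variable, used as a scalar factor, then gives all solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
Assume (1), and let $\G$ be the product of the reduced norm one groups of the components of $B$ which are not division algebras. By Remark~\ref{rem:semisimple} there is a unit $f$ of $\cO[X_1,\dots,X_n]$ such that $f(\Z^n)$ is an arithmetic subgroup of $\G(\Q)$. In each of the other components, an order has only finitely many units of reduced norm one. The central units and the units of reduced norm one generate a subgroup of finite index in $\U(\cO)$, and the central units are finitely generated \cite[Chapter 5]{JdR}. This gives (2).

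Statement (2) implies (3), because $\{u_1,\dots,u_k\}\subseteq\langle u_1\rangle\cdots\langle u_k\rangle$.

Finally assume (3), and let $\Lambda$ be the projection of $\U(\cO)$ to a division component $D$. A polynomial map $\Z^n\to\Lambda$ has constant norm $\pm1$. On a line, a non-constant map would have a leading coefficient of norm zero, which is impossible in $D$. So all such maps are constant, and $\Lambda$ is a product of finitely many cyclic subgroups.

All elements of $\Lambda$ are semisimple. A boundedly generated linear group in characteristic $0$ with this property is virtually abelian \cite[Corollary 1.2]{CRRZ}. If $D$ were exceptional, then $\SL_1(D\otimes\mathbb R)$ would be non-compact. By Borel's density theorem, $\Lambda$ would then contain a Zariski dense subgroup of $\SL_1(D)$, a contradiction. Hence (1) holds.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} N. Avni and C. Meiri, \emph{Bounded generation for $\SL_n(\Lambda)$}, arXiv:2504.15383.
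\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\operatorname{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BHC} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962).
\bibitem{BT} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).
\bibitem{Bor} M. Borovoi, \emph{Abelianization of the second nonabelian Galois cohomology}, Duke Math. J. 72 (1993).
\bibitem{CK} D. Carter and G. Keller, \emph{Bounded elementary generation of $\SL_n(\cO)$}, Amer. J. Math. 105 (1983).
\bibitem{CM} V. Chernousov and A. Merkurjev, \emph{$R$-equivalence and special unitary groups}, J. Algebra 209 (1998).
\bibitem{CRRZ} P. Corvaja, A. Rapinchuk, J. Ren and U. Zannier, \emph{Non-virtually abelian anisotropic linear groups are not boundedly generated}, Invent. Math. 227 (2022).
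\bibitem{CJT} R. Corveleyn, G. Janssens and D. Temmerman, \emph{Representing in Low rank II: Virtual structure and Isomorphism problem}, arXiv:2611.18191.
\bibitem{Deo} V. Deodhar, \emph{On central extensions of rational points of algebraic groups}, Amer. J. Math. 100 (1978).
\bibitem{ER} I. Erovenko and A. Rapinchuk, \emph{Bounded generation of $S$-arithmetic subgroups of isotropic orthogonal groups over number fields}, J. Number Theory 119 (2006).
\bibitem{FV} S. Frisch and L. Vaserstein, \emph{Polynomial parametrization of Pythagorean quadruples, quintuples and sextuples}, J. Pure Appl. Algebra 216 (2012).
\bibitem{Gar} S. Garibaldi, \emph{Kneser--Tits for a rank 1 form of $E_6$ (after Veldkamp)}, Compos. Math. 143 (2007).
\bibitem{Gil} P. Gille, \emph{Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Exp. 983, Ast\'erisque 326 (2009).
\bibitem{JdR} E. Jespers and \'A. del R\'io, \emph{Group ring groups, Vol. 1}, De Gruyter, 2016.
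\bibitem{Kle} E. Kleinert, \emph{Units of classical orders: a survey}, Enseign. Math. 40 (1994).
\bibitem{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.
\bibitem{LN} M. Larsen and D. Q. N. Nguyen, \emph{Polynomial parametrization for $\SL_2$ over quadratic number rings}, Int. Math. Res. Not. (2021).
\bibitem{Mat} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem{Mer} A. Merkurjev, \emph{The norm principle for algebraic groups}, St. Petersburg Math. J. 7 (1996).
\bibitem{MRS} A. Morgan, A. Rapinchuk and B. Sury, \emph{Bounded generation of $\SL_2$ over rings of $S$-integers with infinitely many units}, Algebra Number Theory 12 (2018).
\bibitem{Mor} D. W. Morris, \emph{Bounded generation of $\SL(n,A)$ (after D. Carter, G. Keller, and E. Paige)}, New York J. Math. 13 (2007).
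\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{PRag} G. Prasad and M. S. Raghunathan, \emph{On the Kneser--Tits problem}, Comment. Math. Helv. 60 (1985).
\bibitem{Sko} T. Skolem, \emph{Diophantische Gleichungen}, Springer, 1938.
\bibitem{Ste} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.
\bibitem{Tav} O. Tavgen, \emph{Bounded generation of Chevalley groups over rings of algebraic $S$-integers}, Math. USSR-Izv. 36 (1991).
\bibitem{Tit62} J. Tits, \emph{Une classe d'alg\`ebres de Lie en relation avec les alg\`ebres de Jordan}, Indag. Math. 24 (1962).
\bibitem{Tit66} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9 (1966).
\bibitem{Vas} L. Vaserstein, \emph{Polynomial parametrization for the solutions of Diophantine equations and arithmetic groups}, Ann. of Math. 171 (2010).
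\end{thebibliography}

\end{document}
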